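\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xxx}{\mathbf{x}}

\title[The weak pigeonhole principle via upper rook loci]{Polynomial calculus size of the weak pigeonhole principle via upper rook loci}
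\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For integers $m>n$, let $\PHP^m_n$ be the standard system of clauses asserting that $m$ pigeons fit into $n$ holes. We prove that, over any field, every refutation of $\PHP^m_n$ in polynomial calculus resolution has $\exp(\Omega(n/\log^2m))$ monomials, and $\exp(\Omega(n^{1/3}))$ monomials however large $m$ is. This solves a problem of Razborov; no superpolynomial size bound was known for $m\ge n^2$. The proof uses random linear functionals to cut each line of a refutation down to a cluster of nearby monomials. It then tests the cluster on a locus of matrices containing prescribed rook placements, where additional rooks are invisible in low degree.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\FF$ be a field, let $m>n$, and let $\xxx_{m\times n}=(x_{i,j})$ be a matrix of variables. Each $x_{i,j}$ has a \emph{twin} $\bar x_{i,j}$, which stands for $1-x_{i,j}$. Rows are pigeons and columns are holes. The \emph{pigeonhole principle} $\PHP^m_n$ is the unsolvable system of Boolean equations
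\begin{equation}\label{eq:php}
\prod_{j=1}^n\bar x_{i,j}=0\quad(1\le i\le m),\qquad\qquad x_{i,j}\,x_{i',j}=0\quad(i\ne i',\ 1\le j\le n).
\end{equation}
It is called \emph{weak} when $m$ is much larger than $n$. A refutation in \emph{polynomial calculus resolution} (PCR) derives the constant $1$ from these equations by taking linear combinations and multiplying by variables. Its \emph{size} is the number of monomials that it contains. This system \cite{ABRW,CEI} models Gr\"obner basis computations and simulates resolution.

Haken \cite{Haken} proved that resolution needs exponential size for $m=n+1$. Extra pigeons can only make refutation easier, and the range $m\ge n^2$ resisted attack until the work of Raz \cite{Raz}. The best resolution bound in that range is Razborov's $\exp(\Omega(n/\log^2m))$ \cite{Razborov03,Razborov04}; see \cite{dRNRS} for sparse graphs. In polynomial calculus, Razborov \cite{Razborov98} showed that degree $\Omega(n)$ is necessary for every $m$. Degree bounds lead to exponential size bounds when there are few pigeons \cite{AR,IPS,MN}, but this route gives nothing once $m\ge n^2$.

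Razborov \cite{Razborov15} posed the problem of proving PCR size lower bounds for the weak pigeonhole principle. Garl\'ik, Gryaznov, Ren, and Tzameret \cite{GGRT} record it as unresolved in 2026, and prove such bounds over $\FF_2$ for a different statement, the weak rank principle. The recent results of Braun \cite{Braun} and Pang \cite{Pang} on resolution over parities and polynomials do not cover \eqref{eq:php} either. The first concerns the binary encoding, and the second needs the degree to exceed the square root of the number of variables.

One step of our proof has a parallel in orbit harmonics. Extending work of Rhoades \cite{Rhoades} on permutation matrices, Liu and Zhu \cite{LZ} studied the \emph{upper rook locus} of placements with at least $r$ rooks on an $m\times n$ board. By padding placements with extra rooks and applying Viennot's shadow construction, they found the associated graded ideal of this locus. The requirement of having $r$ rooks contributes only products of $m-r+1$ row sums and products of $n-r+1$ column sums. So long as many rows and columns are spare, polynomials of low degree cannot detect it.

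A pigeon axiom is also a requirement that a rook be present. We prove a similar statement for upper loci built from an arbitrary family of rook placements, with degree measured from an arbitrary monomial. These loci have no symmetry, so we pad directly and do not use shadow lines. We then make this low-degree statement apply to refutations of any degree. Our results are as follows.
\begin{itemize}
\item Every PCR refutation of $\PHP^m_n$, over any field, has size $\exp(\Omega(n/\log^2m))$. For $m$ polynomial in $n$, this is optimal up to a factor of $\log^2n$ in the exponent. For all $m$, the size is $\exp(\Omega(n^{1/3}))$ (Corollary~\ref{cor:weak}). Both bounds match the best ones known for resolution.
\item More generally, if each pigeon is confined to a list of at least $\Delta$ holes, the size is $\exp(\Omega(\Delta/\log^2m))$. This remains true with axioms saying that every hole is occupied (Theorem~\ref{thm:main}).
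\end{itemize}
We do not treat the \emph{functional} variant, which has further axioms forbidding a pigeon to occupy two holes; see Section~\ref{sec:conclusion}.

Lemmas~\ref{lem:filter} and~\ref{lem:family} are versions of the two counting steps in Razborov's pseudo-width method \cite{Razborov03}, and we reprove them in the form needed here. The main new ingredient is a pair of \emph{local functionals} on two random sets of columns. Either one determines the relevant monomials up to a small Hamming distance. When a multiplication disturbs one of them, the other keeps track of those monomials while the first is repaired. The construction of the functionals combines the random functional argument of Alon, Bohman, Holzman, and Kleitman \cite{ABHK} with Valiant--Vazirani isolation \cite{VV}. Separating distant monomials by means of unconstrained variables is also the idea behind Sokolov's split operation \cite{Sokolov}.

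Section~\ref{sec:background} fixes notation and translates monomials into boxes. Section~\ref{sec:loci} introduces the upper loci and proves the padding theorem. Section~\ref{sec:local} constructs the local functionals, and Section~\ref{sec:size} proves the lower bounds. Section~\ref{sec:conclusion} lists open questions.

\section{Background}\label{sec:background}

\subsection{Polynomial calculus resolution}
Write $[n]=\{1,\dots,n\}$, and assume $m\ge2$. A \emph{board} is a set $G\subseteq[m]\times[n]$ of cells with no empty row or column. We put $X_j=\{i:(i,j)\in G\}$ and let $\Delta$ be the least number of cells in a row. A \emph{rook placement} is a subset of $G$ with at most one cell in each row and each column.

\begin{definition}\label{def:php}
The system $\PHP(G)$ has variables $x_{i,j},\bar x_{i,j}$ for $(i,j)\in G$. Its axioms are
\begin{itemize}
\item the pigeon axioms $Q_i=\prod_{j:(i,j)\in G}\bar x_{i,j}$ for $i\in[m]$,
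\item the hole axioms $x_{i,j}x_{i',j}$ for distinct $i,i'\in X_j$,
\item the onto axioms $\prod_{i\in X_j}\bar x_{i,j}$ for $j\in[n]$, and
\item the Boolean axioms $x_{i,j}^2-x_{i,j}$, $\ \bar x_{i,j}^2-\bar x_{i,j}$, and $x_{i,j}+\bar x_{i,j}-1$.
\end{itemize}
\end{definition}

A \emph{PCR refutation} is a sequence of polynomials over $\FF$ ending in $1$. Each line is an axiom, an $\FF$-linear combination of earlier lines, or an earlier line multiplied by a variable. We bound the number of \emph{distinct} monomials in a refutation, which is at most its size. A refutation of $\PHP^m_n$ is in particular a refutation of $\PHP([m]\times[n])$.

\subsection{Orbit harmonics}
For a finite locus $\UUU$ of matrices, let $\II(\UUU)\subseteq\FF[\xxx_{m\times n}]$ be its vanishing ideal and let $\FF[\UUU]$ be the space of functions $\UUU\to\FF$. The ideal $\gr\II(\UUU)$ is spanned by the top-degree forms of the elements of $\II(\UUU)$. Orbit harmonics studies $\FF[\UUU]$ through the graded quotient by this ideal, that is, through the filtration of $\FF[\UUU]$ by degree.

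For $J\subseteq[n]$, our ambient locus is
\begin{equation}
\ZZZ_J=\prod_{j\in J}X_j,\qquad\ZZZ=\ZZZ_{[n]}.
\end{equation}
We identify $y=(y_j)\in\ZZZ_J$ with the $0/1$ matrix on the columns $J$ whose ones are in the cells $(y_j,j)$. A row may contain several ones. Under $\bar x_{i,j}=1-x_{i,j}$, every line of a refutation becomes an element of $\FF[\ZZZ]=\bigotimes_j\FF[X_j]$. The hole, onto, and Boolean axioms all become zero.

\subsection{Boxes}
A \emph{box} is a product $M=\prod_jM_j$ of nonempty sets $M_j\subseteq X_j$. We identify sets with their indicator functions, and write $M_J=\prod_{j\in J}M_j$ and $\one=\prod_jX_j$. Every monomial in the variables and their twins restricts on $\ZZZ$ to a box or to zero. Define the distances
\begin{equation}
d_J(M,M')=|\{j\in J:M_j\ne M'_j\}|,\qquad d=d_{[n]}.
\end{equation}
For example, on the full $3\times4$ board the monomial $x_{1,1}\bar x_{2,2}\bar x_{2,4}$ is the box
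\[
\{1\}\times\{1,3\}\times\{1,2,3\}\times\{1,3\},
\]
which has distance $3$ from $\one$.

For a box $C$ on the columns $J$, let $V_e(C)\subseteq\FF[\ZZZ_J]$ be the span of the boxes within distance $e$ of $C$. The space $V_e(\one)$ consists exactly of the functions given by polynomials of degree at most $e$. Thus $V_e(C)$ is the filtration of orbit harmonics, recentered at $C$.

From now on, fix an integer $s\ge1$ and a set $\MMM$ of boxes with $\ln|\MMM|\le s$. Put $L=\lceil\log_2m\rceil$ and
\begin{equation}\label{eq:parameters}
D_0=44Ls,\quad D=6D_0,\quad w_0=6Ls,\quad w=10w_0,\quad\gamma=128Ls,\quad\delta=4\gamma.
\end{equation}
These values satisfy
\begin{equation}\label{eq:slack}
\delta=\gamma+2w+D.
\end{equation}

\subsection{Tail bounds}
If $Y$ is a sum of independent $0/1$ random variables with mean $\mu$, and $\nu\ge\mu$, then the Chernoff bounds give
\begin{equation}\label{eq:chernoff}
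\Pr[Y\le\mu/2]\le\exp(-\mu/8),\qquad\Pr[Y\ge2\nu]\le\exp(-\nu/3).
\end{equation}

\section{The loci $\UUU_K$ and their structure}\label{sec:loci}

In this section $W\subseteq[n]$ is any set of columns.

\subsection{Padding}
Let $\RRR$ be a family of rook placements in the columns $W$ which contains $\varnothing$ and is closed under taking subsets.

\begin{definition}\label{def:upper}
For $K\subseteq[m]$, the \emph{upper locus} $\UUU_K\subseteq\ZZZ_W$ consists of the matrices that contain some $\rho\in\RRR$ whose set of rows is $K$.
\end{definition}

We have $\UUU_\varnothing=\ZZZ_W$, and $\UUU_{K'}\subseteq\UUU_K$ whenever $K\subseteq K'$. The next result says that this containment cannot be detected in low degree when there is enough room for padding.

\begin{theorem}\label{thm:padding}
Let $C$ be a box on $W$, let $K\subseteq[m]$, and let $i\in[m]\setminus K$. Suppose that for each $\rho\in\RRR$ with row set $K$ there are more than $e$ columns $j\in W$ such that $i\in C_j$ and $\rho\cup\{(i,j)\}\in\RRR$. Then every $f\in V_e(C)$ that vanishes on $\UUU_{K\cup\{i\}}$ also vanishes on $\UUU_K$.
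\end{theorem}

\begin{proof}
Let $y\in\UUU_K$ contain $\rho\in\RRR$ with row set $K$. Choose a set $J$ of $e+1$ columns as in the hypothesis. None of them meets $\rho$. For $E\subseteq J$, let $y^E$ be obtained from $y$ by changing $y_j$ to $i$ for all $j\in E$. If $E\ne\varnothing$, then $y^E$ contains $\rho\cup\{(i,j)\}$ for any $j\in E$, so $y^E\in\UUU_{K\cup\{i\}}$.

\textbf{Claim:} Every $f\in V_e(C)$ satisfies
\begin{equation}\label{eq:padding}
\sum_{E\subseteq J}(-1)^{|E|}\Big(\prod_{j\in E}C_j(y_j)\Big)f(y^E)=0.
\end{equation}

By linearity we may assume that $f$ is a box $M$ within distance $e$ of $C$. The left side then factors as
\[
\prod_{j\in W\setminus J}M_j(y_j)\cdot\prod_{j\in J}\big(M_j(y_j)-C_j(y_j)M_j(i)\big).
\]
Since $|J|>e$, some $j\in J$ has $M_j=C_j$. Its factor is zero because $C_j(i)=1$. This proves the claim.

If $f$ vanishes on $\UUU_{K\cup\{i\}}$, only the term $E=\varnothing$ survives in \eqref{eq:padding}. Hence $f(y)=0$.
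\end{proof}

The simplest case shows the parallel with \cite{LZ}. It is not needed later.

\begin{corollary}\label{cor:full}
Let $G=[m]\times[n]$ and $W=[n]$, let $\RRR$ contain all rook placements, and let $1\le|K|=r\le n<m$. Then $\gr\II(\UUU_K)$ and $\gr\II(\ZZZ)$ agree in degrees at most $n-r$. In degree $n-r+1$, every product of $n-r+1$ distinct column sums $\sum_{i\in K}x_{i,j}$ lies in the first ideal and not in the second.
\end{corollary}

\begin{proof}
Applying Theorem~\ref{thm:padding} $r$ times with $C=\one$ and $e=n-r$ shows that $\II(\UUU_K)$ and $\II(\ZZZ)$ contain the same polynomials of degree at most $n-r$. If $|J|=n-r+1$, then $f=\prod_{j\in J}(\sum_{i\in K}x_{i,j}-1)$ vanishes on $\UUU_K$ but not on $\ZZZ$. Suppose that some $g\in\II(\ZZZ)$ had the same top-degree form. Then $f-g\in\II(\UUU_K)$ would have degree at most $n-r$, which would force $f\in\II(\ZZZ)$.
\end{proof}

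\subsection{A family of placements adapted to $\MMM$}
We now choose $\RRR$ so that the boxes which severely restrict many rows vanish on the upper loci. For a box $M$ and a row $i$, put
\begin{equation}
A_i(M)=\{j\in W:i\in M_j\},\qquad a_i(M)=|A_i(M)|.
\end{equation}
Clearly
\begin{equation}\label{eq:lipschitz}
|a_i(M)-a_i(M')|\le d(M,M').
\end{equation}
Given thresholds $\tau_1,\dots,\tau_m$, call the row $i$ \emph{tight} in $M$ if $a_i(M)\le\tau_i$, and \emph{heavy} in $M$ if $a_i(M)\le\tau_i+\delta$. The following is Razborov's filter lemma \cite{Razborov03}.

\begin{lemma}\label{lem:filter}
There are thresholds $\tau_i\in\{0,\delta,\dots,L\delta\}$ such that every $M\in\MMM$ has at least $w_0$ tight rows or at most $w$ heavy rows.
\end{lemma}

\begin{proof}
Choose the $\tau_i$ independently, with $\Pr[\tau_i\ge k\delta]=2^{-k}$ for $0\le k\le L$. Fix $M$ and $i$, and let $k=\lceil a_i(M)/\delta\rceil$. The row $i$ is tight when $\tau_i\ge k\delta$ and heavy when $\tau_i\ge(k-1)\delta$. If $k\le L$, it is at most twice as likely to be heavy as to be tight. If $k>L$, it is heavy with probability at most $2^{-L}\le1/m$. So the expected numbers $\mu$ of tight rows and $\mu'$ of heavy rows satisfy $\mu'\le2\mu+1$.

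We apply \eqref{eq:chernoff}. If $\mu\ge2w_0$, there are fewer than $w_0$ tight rows with probability at most $\exp(-w_0/4)$. If $\mu<2w_0$, then $\mu'\le5w_0$, and there are more than $w$ heavy rows with probability at most $\exp(-5w_0/3)$. Since $|\MMM|\exp(-w_0/4)\le\exp(-s/2)<1$, some choice works for every $M\in\MMM$.
\end{proof}

Fix such thresholds, and let $K(M)$ be the set of heavy rows of $M$. Call $M\in\MMM$ \emph{live} if $|K(M)|\le w$, and \emph{dead} otherwise. For each dead box $M$, fix a set $T(M)$ of exactly $w_0$ tight rows. The next lemma is a polynomial form of the dimension count in \cite{Razborov03}.

\begin{lemma}\label{lem:family}
There is a family $\RRR$ of rook placements in the columns $W$, containing $\varnothing$ and closed under subsets, with the following properties.
\begin{enumerate}
\item If $\rho\in\RRR$ has no rook in row $i$, then fewer than $\tau_i+\gamma+|\rho|$ cells $(i,j)\in G$ with $j\in W$ satisfy $\rho\cup\{(i,j)\}\notin\RRR$.
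\item If $M\in\MMM$ is dead, then $M_W$ vanishes on $\UUU_{T(M)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell_i=\tau_i+\gamma$. Consider the polynomials $\psi\in\QQ[z_1,\dots,z_m]$ of degree less than $\ell_i$ in each $z_i$. They form a space of dimension $N=\prod_i\ell_i$. (The field $\QQ$ is only used to define $\RRR$ and is unrelated to $\FF$.) If $\rho$ is a set of cells in distinct rows, let $\psi|_\rho$ be the result of substituting $z_i=j$ for all $(i,j)\in\rho$.

For every dead $M$ and every $\rho=\{(i,j_i):i\in T(M)\}$ with $j_i\in A_i(M)$, impose the condition that $\psi|_\rho$ is the zero polynomial. We have $\tau_i/\ell_i\le1-1/(4L+1)\le1-1/(5L)$. The number of linear equations imposed by one dead box is therefore at most
\[
\prod_{i\in T(M)}\tau_i\prod_{i\notin T(M)}\ell_i\le N\Big(1-\frac1{5L}\Big)^{w_0}\le N\exp(-6s/5).
\]
There are fewer than $N$ equations in all, so they have a solution $\psi\ne0$.

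Let $\RRR$ consist of the rook placements $\rho$ in the columns $W$ with $\psi|_\rho\ne0$. It contains $\varnothing$ and is closed under subsets. For $\rho\in\RRR$ with no rook in row $i$, fewer than $\ell_i$ substitutions $z_i=j$ annihilate $\psi|_\rho$, and only $|\rho|$ columns meet $\rho$. This gives (1). If $y\in\UUU_{T(M)}$ contains $\rho\in\RRR$ with row set $T(M)$, then $\psi|_\rho\ne0$ forces $j\notin A_i(M)$ for some $(i,j)\in\rho$. Thus $y_j=i\notin M_j$, which gives (2).
\end{proof}

From now on the upper loci are formed with this family. The following proposition is all that Section~\ref{sec:size} needs from them.

\begin{proposition}\label{prop:transfer}
Let $C\in\MMM$ be live.
\begin{enumerate}
\item If $M\in\MMM$ is dead and $d(M,C)\le D$, then $M_W$ vanishes on $\UUU_{K(C)}$.
\item If $C'\in\MMM$ is live and $f\in V_D(C_W)$ vanishes on $\UUU_{K(C')}$, then $f$ vanishes on $\UUU_{K(C)}$.
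\end{enumerate}
\end{proposition}

\begin{proof}
For $i\in T(M)$, Inequality~\eqref{eq:lipschitz} gives $a_i(C)\le\tau_i+D\le\tau_i+\delta$. Hence $T(M)\subseteq K(C)$, and (1) follows from Lemma~\ref{lem:family}(2).

For (2), note that $f$ vanishes on the smaller locus $\UUU_{K(C)\cup K(C')}$. We remove the rows of $K(C')\setminus K(C)$ one at a time. Each such row $i$ has $a_i(C)>\tau_i+\delta$, and the row sets involved have at most $2w$ elements. By Lemma~\ref{lem:family}(1) and Equation~\eqref{eq:slack}, a placement in $\RRR$ with at most $2w$ rooks and none in row $i$ can be extended within $\RRR$ by $(i,j)$ for more than
\[
(\tau_i+\delta)-(\tau_i+\gamma+2w)=D
\]
columns $j\in A_i(C)$. So Theorem~\ref{thm:padding} applies with $e=D$ at each step.
\end{proof}

\section{Local functionals}\label{sec:local}

Proposition~\ref{prop:transfer} concerns boxes near a single center, whereas a line of a refutation may contain boxes that are far apart. In this section we build linear functionals that separate such boxes.

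\subsection{One column}
Over $\FF_2$, a uniformly random functional would serve in the next lemma, with probability $1/2$. Over a general field we isolate one coordinate at a random scale, as in \cite{VV}.

\begin{lemma}\label{lem:column}
Let $|X|\le m$ and let $v\in\FF[X]$ be nonzero. There is a random linear functional $\varphi$ on $\FF[X]$ such that $\varphi(v)\ne0$ always, and
\[
\Pr[\varphi(B)=0]\ge\frac1{22L}
\]
for every set $B\subseteq X$ whose indicator is not a scalar multiple of $v$.
\end{lemma}

\begin{proof}
Rescale $v$ so that $v(g)=1$ for some $g\in X$. With probability $1/2$, let $\varphi(u)=u(g)$. Otherwise, make the following choices.
\begin{itemize}
\item Choose $h\in[L]$ uniformly.
\item Put each $a\in X\setminus\{g\}$ into a set $H$ independently with probability $2^{-h}$.
\item For each $a\in H$, choose $b_a$ uniformly from $\{0,1\}\setminus\{v(a)\}$.
\end{itemize}
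Then let
\[
\varphi(u)=u(g)-\sum_{a\in H}\frac{u(a)-v(a)u(g)}{b_a-v(a)}.
\]
In both cases $\varphi(v)=1$.

If $g\notin B$, the first case gives $\varphi(B)=0$. Suppose that $g\in B$, and let $E=\{a:B(a)\ne v(a)\}$. This set is nonempty and omits $g$, so its size $k$ satisfies $1\le k<2^L$. In the second case, $2^{h-1}\le k<2^h$ holds with probability $1/L$. Given this, $H\cap E$ is a single element $a$ with probability
\[
k2^{-h}(1-2^{-h})^{k-1}\ge\tfrac12(1-2^{-h})^{2^h-1}\ge\tfrac12\exp(-1).
\]
Given that, $b_a=B(a)$ with probability at least $1/2$. When all these events occur, the term indexed by $a$ equals $1$ and the other terms of the sum vanish, so $\varphi(B)=0$. The total probability is at least $\exp(-1)/(8L)\ge1/(22L)$.
\end{proof}

\subsection{Many columns}

\begin{definition}\label{def:local}
Let $\Sigma\subseteq[n]$. A linear functional $\lambda$ on $\FF[\ZZZ_\Sigma]$ \emph{sees} a box $M$ if $\lambda(M_\Sigma)\ne0$. It is \emph{local} if any two boxes $M,M'\in\MMM$ that it sees satisfy $d_\Sigma(M,M')\le D_0$.
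\end{definition}

\begin{proposition}\label{prop:span}
The local functionals span the dual space of $\FF[\ZZZ_\Sigma]$.
\end{proposition}

\begin{proof}
The space has finite dimension, so it is enough to find, for each nonzero $f\in\FF[\ZZZ_\Sigma]$, a local $\lambda$ with $\lambda(f)\ne0$. We construct $\lambda=\bigotimes_{j\in\Sigma}\varphi_j$ one column at a time.

On reaching column $j$, suppose that applying the earlier functionals to $f$ has left a nonzero function of the remaining columns. Fix values of the columns after $j$ for which this function restricts to a nonzero $v_j\in\FF[X_j]$. Draw $\varphi_j$ from Lemma~\ref{lem:column} with $v=v_j$, using fresh randomness. Since $\varphi_j(v_j)\ne0$, the function left after applying $\varphi_j$ is again nonzero. At the end, $\lambda(f)\ne0$.

Let $M,M'\in\MMM$ satisfy $d_\Sigma(M,M')>D_0$. Distinct nonempty sets have nonproportional indicators. So if $M_j\ne M'_j$, at least one of these two sets is not a multiple of $v_j$. Conditionally on all earlier choices, we then have $\varphi_j(M_j)\varphi_j(M'_j)=0$ with probability at least $1/(22L)$. Because $\lambda(M_\Sigma)=\prod_j\varphi_j(M_j)$, the probability that $\lambda$ sees both boxes is at most
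\[
\Big(1-\frac1{22L}\Big)^{D_0}\le\exp(-2s).
\]
There are fewer than $\exp(2s)$ unordered pairs of boxes, so $\lambda$ is local with positive probability.
\end{proof}

When $\Sigma$ is random, closeness on $\Sigma$ implies closeness on all columns.

\begin{lemma}\label{lem:partition}
If $\Delta\ge48L$, there is a partition $[n]=W\sqcup\Sigma_1\sqcup\Sigma_2$ with the following properties.
\begin{enumerate}
\item Every row has more than $\Delta/6$ cells of $G$ in the columns $W$.
\item If a local functional on $\FF[\ZZZ_{\Sigma_1}]$ or on $\FF[\ZZZ_{\Sigma_2}]$ sees $M,M'\in\MMM$, then $d(M,M')\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assign the columns to the three parts uniformly and independently, and use \eqref{eq:chernoff}. Property (1) fails with probability at most $m\exp(-\Delta/24)\le2^L\exp(-2L)<1/2$.

If $d(M,M')>D=6D_0$, then for $t=1,2$ we have
\[
\Pr[d_{\Sigma_t}(M,M')\le D_0]\le\exp(-D/24)\le\exp(-11s).
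\]
Summing over $t$ and over unordered pairs gives at most $\exp(-9s)<1/2$. If none of these events occurs, (2) holds.
\end{proof}

\section{Size lower bounds}\label{sec:size}

Assume that $\one\in\MMM$ and that
\begin{equation}\label{eq:assumption}
\Delta\ge6144L^2s.
\end{equation}
Fix a partition from Lemma~\ref{lem:partition}, and apply Section~\ref{sec:loci} to its part $W$. For functionals $\lambda_t$ on $\FF[\ZZZ_{\Sigma_t}]$ and a function
\[
P\in\FF[\ZZZ]=\FF[\ZZZ_W]\otimes\FF[\ZZZ_{\Sigma_1}]\otimes\FF[\ZZZ_{\Sigma_2}],
\]
write $P[\lambda_1,\lambda_2]=(\mathrm{id}\otimes\lambda_1\otimes\lambda_2)(P)\in\FF[\ZZZ_W]$. For a box this is
\begin{equation}\label{eq:contraction}
M[\lambda_1,\lambda_2]=\lambda_1(M_{\Sigma_1})\,\lambda_2(M_{\Sigma_2})\,M_W.
\end{equation}

\begin{definition}\label{def:null}
A \emph{test} is a triple $(C,\lambda_1,\lambda_2)$, where $C\in\MMM$ is live and $\lambda_t$ is a local functional on $\FF[\ZZZ_{\Sigma_t}]$ that sees $C$, for $t=1,2$. A function $P\in\FF[\ZZZ]$ is \emph{null} if $P[\lambda_1,\lambda_2]$ vanishes on $\UUU_{K(C)}$ for every test.
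\end{definition}

The null functions form a vector space. We show that it contains the axioms, omits $\one$, and is closed under the multiplications that occur in a refutation.

\begin{lemma}\label{lem:axiom}
If the pigeon axiom $Q_i$ restricts to a box in $\MMM$, then that box is null.
\end{lemma}

\begin{proof}
Let $(C,\lambda_1,\lambda_2)$ be a test. By \eqref{eq:contraction}, we may assume that $\lambda_1$ sees $Q_i$. Then $d(Q_i,C)\le D$ by Lemma~\ref{lem:partition}(2). Since $a_i(Q_i)=0$, we obtain $a_i(C)\le D\le\delta$, so $i\in K(C)$. Every matrix of $\UUU_{K(C)}$ therefore has a one in row $i$, and $(Q_i)_W$ vanishes on it.
\end{proof}

\begin{lemma}\label{lem:one}
The function $\one$ is not null.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:partition}(1) and \eqref{eq:assumption}, every row satisfies
\[
a_i(\one)>\Delta/6\ge2L\delta\ge(L+1)\delta\ge\tau_i+\delta.
\]
So $K(\one)=\varnothing$ and $\one$ is live. Proposition~\ref{prop:span} gives local functionals $\lambda_1,\lambda_2$ that see $\one$. Then $\one[\lambda_1,\lambda_2]$ is a nonzero constant on the nonempty locus $\UUU_\varnothing=\ZZZ_W$.
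\end{proof}

The next lemma is the reason for having two functionals.

\begin{lemma}\label{lem:multiply}
Let $P$ be a null function in the span of $\MMM$, and let $u\in\FF[\ZZZ]$ depend on only one column $j$. Then $uP$ is null.
\end{lemma}

\begin{proof}
Let $(C,\lambda_1,\lambda_2)$ be a test. If $j\in W$, then $(uP)[\lambda_1,\lambda_2]=u\cdot P[\lambda_1,\lambda_2]$, which vanishes on $\UUU_{K(C)}$.

Otherwise, by symmetry, assume that $j\in\Sigma_1$. By Proposition~\ref{prop:span}, the functional $g\mapsto\lambda_1(ug)$ on $\FF[\ZZZ_{\Sigma_1}]$ is a linear combination of local functionals $\kappa$. Hence $(uP)[\lambda_1,\lambda_2]$ is a linear combination of the functions $P[\kappa,\lambda_2]$. It remains to prove the following.

\textbf{Claim:} For every local functional $\kappa$ on $\FF[\ZZZ_{\Sigma_1}]$, the function $f=P[\kappa,\lambda_2]$ vanishes on $\UUU_{K(C)}$.

Let $\CCC\subseteq\MMM$ be the set of boxes seen by both $\kappa$ and $\lambda_2$. By \eqref{eq:contraction}, $f$ is a linear combination of the $M_W$ with $M\in\CCC$. The functional $\kappa$ need not see $C$, but $\lambda_2$ does. So Lemma~\ref{lem:partition}(2) gives $d(M,C)\le D$ for every $M\in\CCC$. In particular $f\in V_D(C_W)$.

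If $\CCC$ contains no live box, the claim follows from Proposition~\ref{prop:transfer}(1). If $C'\in\CCC$ is live, then $(C',\kappa,\lambda_2)$ is a test. Since $P$ is null, $f$ vanishes on $\UUU_{K(C')}$. The claim now follows from Proposition~\ref{prop:transfer}(2).
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $\FF$ be any field, let $m\ge2$, and let $G\subseteq[m]\times[n]$ be a board with at least $\Delta$ cells in each row. If $\PHP(G)$ has a PCR refutation over $\FF$ with $S$ distinct monomials, then
\[
\ln S>\frac{\Delta}{6144\lceil\log_2m\rceil^2}-1.
\]
\end{theorem}

\begin{proof}
Let $\MMM$ be the set of boxes obtained by restricting the monomials of the refutation to $\ZZZ$, and let $s=\max\{1,\lceil\ln S\rceil\}$. Then $\one\in\MMM$ and $\ln|\MMM|\le s$, and every line restricts to an element of the span of $\MMM$.

Suppose that \eqref{eq:assumption} holds. Each axiom used in the refutation restricts either to zero or to a box covered by Lemma~\ref{lem:axiom}, so it is null. Linear combinations of null lines are null. Every variable depends on one column, so Lemma~\ref{lem:multiply} covers the multiplication rule. By induction every line is null, including the last. This contradicts Lemma~\ref{lem:one}. Therefore
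\begin{equation}\label{eq:final}
\Delta<6144L^2s,
\end{equation}
and the theorem follows from $s\le\ln S+1$.
\end{proof}

\begin{corollary}\label{cor:weak}
Let $m>n\ge1$. If a PCR refutation of $\PHP^m_n$ over any field has $S$ distinct monomials, then
\[
\ln S>\max\Big\{\frac{n}{6144\lceil\log_2m\rceil^2},\ \frac{n^{1/3}}{30}\Big\}-1.
\]
The same holds if the onto axioms are allowed.
\end{corollary}

\begin{proof}
The first bound is Theorem~\ref{thm:main} for the full board. For the second, let $I$ be the set of rows whose pigeon axioms are used, so that $|I|\le S$. We have $|I|>n$, since otherwise all the axioms used would vanish at some point of $\ZZZ$. Substitute $x_{i,j}=0$ and $\bar x_{i,j}=1$ for $i\notin I$. This yields a refutation for the board $I\times[n]$ with at most $S$ distinct monomials. With $s=\lceil\ln S\rceil$ we have $\lceil\log_2|I|\rceil\le2s$, so \eqref{eq:final} gives $n<24576s^3<(30s)^3$.
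\end{proof}

\begin{remark}\label{rmk:extension}
The proof of Theorem~\ref{thm:main} uses only the restrictions of the lines to $\ZZZ$. It therefore remains valid if we add any number of extension variables, each defined as a Boolean function of the variables in a single column. Their defining axioms vanish on $\ZZZ$, and monomials in them still restrict to boxes or to zero.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

The \emph{functional} pigeonhole principle adds the axioms $x_{i,j}x_{i,j'}$ for $j\ne j'$ to \eqref{eq:php}. Razborov's resolution bound \cite{Razborov03} holds for this variant, but our argument does not extend to it. The natural ambient locus is then the set of all rook placements, which is not a product over columns. On that locus the pigeon axiom also becomes the linear form $1-\sum_jx_{i,j}$. We expect the bound to persist.

\begin{conjecture}\label{conj:functional}
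There is an $\varepsilon>0$ such that, for all large $n$, all $m>n$, and all fields, PCR refutations of the functional pigeonhole principle have size at least $\exp(n^\varepsilon)$.
\end{conjecture}

The standard monomial basis of \cite{LZ} describes the low-degree relations on the functional locus. An analogue of Proposition~\ref{prop:span} modulo those relations would be a natural first step.

The correct exponent is also unknown. Buss and Pitassi \cite{BP} gave resolution refutations of $\PHP^m_n$ of size $\exp(O(\sqrt{n\log n}))$ when $m$ is large enough. Together with Corollary~\ref{cor:weak}, this places the exponent for PCR between $1/3$ and $1/2$, which is the same gap as for resolution.

\begin{problem}\label{prob:exponent}
Determine the least size of a PCR refutation of $\PHP^m_n$ when $m$ is unbounded. Is it superpolynomially smaller than the least size of a resolution refutation?
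\end{problem}

\end{document}
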